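\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Ev}{\overline{\mathbb E}}
\newcommand{\PP}{\mathbb P}
\newcommand{\WW}{\mathbb W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\dk}{\frac{dk}{(2\pi)^3}}
\allowdisplaybreaks

\title{Renormalized dynamics of a tracer particle in a dilute Bose gas in the thermodynamic limit}
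\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a tracer particle placed in the ground state of a three-dimensional Bose gas. All interactions are repulsive, bounded and of short range, with no smallness assumption. We take the thermodynamic limit first, and then the dilute limit at fixed polaronic coupling. We prove that the dynamics converges in norm, up to a phase, to that of the renormalized Bogoliubov-Fröhlich Hamiltonian on $\R^3$, in which the tracer has a contact coupling to the phonons. The limit depends on the potentials only through their scattering lengths.
\end{abstract}

\section{Introduction}

The standard model for an impurity in a cold Bose gas is a particle in $\R^3$ with a linear contact coupling to Bogoliubov's phonons. Two features of this model are essential. It is translation invariant with gapless phonons, so that it can describe the emission of sound and Landau's criterion. It is also ultraviolet singular, and has to be renormalized. The first feature comes from the infinite extent of the gas, the second from its diluteness. In this article we derive the model, with both features, from the many-body Schrödinger equation.

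Let $V,W:\R^3\to[0,\infty)$ be bounded, measurable, radial, compactly supported and not zero almost everywhere, and let $\kappa>0$. For small $\eps>0$ set
\[
\rho=\eps^{-2},\qquad V_\eps=\eps^{-4}V(\cdot/\eps^2),\qquad W_\eps=\eps^{-2}W(\cdot/\eps).
\]
We put $N$ bosons and the tracer on the torus $\T=\R^3/L\mathbb Z^3$ with $L^3=N/\rho$. Functions on $\R^3$ are periodized whenever they are used on $\T$. The Hamiltonian on $L^2(\T)\otimes L^2(\T)^{\otimes_sN}$ is
\begin{equation}\label{eq:H}
H_N=-\kappa\Delta_x+H_N^B+\sum_{j=1}^NW_\eps(x-y_j),\qquad
H^B_N=-\sum_{j=1}^N\Delta_j+\sum_{j<k}V_\eps(y_j-y_k).
\end{equation}
We denote the positive normalized ground state of $H_N^B$ by $\Psi$ and its energy by $E_N$. We first let $N\to\infty$ and afterwards $\eps\to0$.

\subsection{Effective models for the tracer}

For mean-field interactions on the unit torus, the Bogoliubov-Fröhlich Hamiltonian was derived by Myśliwy and Seiringer~\cite{MS} for the spectrum and by Lampart and Pickl~\cite{LP} for the dynamics. The latter article raises two further problems: gases of large volume, and dilute gases, for which the renormalized operator of~\cite{L} should appear.

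These problems have since been treated separately. Lampart and Triay~\cite{LT} derived the renormalized operator from~\eqref{eq:H} with $L=1$, the Gross-Pitaevskii regime, and proposed connecting their derivation to the model on $\R^3$ studied in~\cite{HL}. Lampart, Pickl and Spruck~\cite{LPS} obtained a translation-invariant model with a regular coupling, for mean-field interactions and volumes much smaller than $\rho^{1/3}$.

For the gas without tracer, the thermodynamic ground state energy is given by the Lee-Huang-Yang formula~\cite{YY,BCS,FS}. We use only the upper bound. Condensation and Bogoliubov's depletion formula in the thermodynamic limit were recently announced in~\cite{OAI}. We do not use or assume condensation.

\subsubsection{Heuristics of the dilute scaling}

After multiplying lengths by $\eps^{-2}$, the gas has the fixed potential $V$ and density $\eps^4$. Our limit is therefore the usual dilute limit of the infinite gas, in units where the healing length is of order one. Let $f_V$, $f_W$ tend to one at infinity and solve
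\[
(-2\Delta+V)f_V=0,\qquad (-(1+\kappa)\Delta+W)f_W=0 .
\]
The corresponding scattering lengths $a_V$, $a_W$ are given by
\[
\mu:=\int Vf_V=8\pi a_V,\qquad \gamma:=\int Wf_W=4\pi(1+\kappa)a_W .
\]
At low energy, $V_\eps$ and $W_\eps$ act like $\mu\eps^2\delta$ and $\gamma\eps\delta$. We measure the density and its fluctuations by
\begin{equation}
n(g)=\eps^2\sum_jg(y_j),\qquad \phi(g)=\eps^{-1}\Big(n(g)-\int g\Big).
\end{equation}
The interaction with the tracer is then formally $\gamma/\eps+\gamma\phi(\delta_x)$. So the scaling of $W$, which is that of~\cite{LT}, keeps the coupling to the fluctuations of order one.

\subsubsection{Heuristics of Bogoliubov theory}

Bogoliubov theory predicts phonons with dispersion relation $\omega(k)=\sqrt{k^4+2\mu k^2}$, and that for real $g$ the variable $\phi(g)$ becomes the field
\[
\Phi(g)=a(S^{1/2}g)+a^*(S^{1/2}g),\qquad S(k)=k^2/\omega(k),
\]
on the Fock space $\mathcal F$ over $L^2(\R^3)$, with vacuum $\Omega$. Let $\delta^\Lambda_x$ be $\delta_x$ restricted to momenta $|k|\le\Lambda$, and define on $\mathcal H=L^2(\R^3)\otimes\mathcal F$
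\[
H_\Lambda=-\kappa\Delta_x+d\Gamma(\omega)+\gamma\Phi(\delta_x^\Lambda).
\]
Lampart~\cite{L} proved that there are numbers $E_\Lambda$, with a linear and a logarithmic divergence, and a self-adjoint operator $H^\BF$, bounded below, such that
\begin{equation}\label{eq:BF}
H_\Lambda-E_\Lambda\to H^\BF\qquad(\Lambda\to\infty)
\end{equation}
in the norm resolvent sense. This is the renormalized Bogoliubov-Fröhlich Hamiltonian. It is unique up to an additive constant.

\subsection{The ground-state representation}

In infinite volume the ground state contains infinitely many particles outside the condensate, so we do not count excitations. We use the exact ground state as a reference instead. Let $\PP$ be the probability measure $\Psi^2dy_1\cdots dy_N$ and $\E$ its expectation. Multiplication by $\Psi$ identifies $H^B_N-E_N$ with the diffusion operator
\[
\cL=-\sum_j(\Delta_j+2D_j\cdot\nabla_j),\qquad D_j=\nabla_j\log\Psi,
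\]
on $L^2(\PP)$, whose form is $\E|\nabla F|^2$. It satisfies $\cL e^F=(\cL F-\nabla F\cdot\nabla F)e^F$ and
\begin{equation}\label{eq:calc}
\nabla\phi(g)\cdot\nabla\phi(g')=n(\nabla g\cdot\nabla g'),\qquad \cL\phi(g)=-\phi(\Delta g)+Q(g),
\end{equation}
where $Q(g)=-2\eps\sum_j\nabla g(y_j)\cdot D_j$.

In the same way we view $\mathcal F$ as the $L^2$-space of the Gaussian field $\Phi$, with $\Omega=1$. There $d\Gamma(\omega)$ obeys the same chain rule, with $n$ replaced by the integral, and it maps $\Phi(g)$ to $\Phi(\omega g)$. The deviation from Bogoliubov theory is thus measured by
\begin{equation}
R(g):=\cL\phi(g)-\phi(\omega g)=Q(g)-\phi(\varpi g),\qquad \varpi:=\omega(-i\nabla)+\Delta .
\end{equation}
Describing phonons by functions of the density multiplying $\Psi$ goes back to Feynman~\cite{F1}, see also~\cite{RC}. The smallness of $R$ is analogous to the Boltzmann-Gibbs principle for interacting diffusions~\cite{Sp}.

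\section{Main Result}

Let $\cD\subset\mathcal H$ be the span of the vectors $f\otimes e^{i\Phi(g)}\Omega$, with $f\in C_c^\infty(\R^3)$ and $g$ a real Schwartz function. This space is dense. Define the linear map $\iota_N$ on $\cD$ by
\[
\iota_N\big(f\otimes e^{i\Phi(g)}\Omega\big)=f\otimes e^{i\phi(g)}\Psi .
\]
For $g=0$ this is a bare tracer added to the ground state of the gas.

\begin{theorem}\label{thm:main}
Let $V$, $W$, $\kappa$ be as above. There are real numbers $\mathsf e=\mathsf e(\eps,N)$ such that $\hat H=H_N-E_N-\mathsf e$ has the following property. For all $\Theta,\Theta'\in\cD$ and every bounded continuous function $F$ on $\R$,
\[
\lim_{\eps\to0}\limsup_{N\to\infty}\Big|\,\big\|F(\hat H)\iota_N\Theta-\iota_N\Theta'\big\|-\big\|F(H^\BF)\Theta-\Theta'\big\|\,\Big|=0 .
\]
For $F(\lambda)=e^{-it\lambda}$ this holds uniformly for $t$ in compact subsets of $\R$.
\end{theorem}

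The proof is given in the next section. The shift $\mathsf e$ is defined in~\eqref{eq:e} and equals $(\gamma+o(1))/\eps$. Since $\Theta'$ can be arbitrarily close to $e^{-itH^\BF}\Theta$, the theorem is a norm approximation of the full wave function. By polarization it also gives weak convergence of the spectral measures.

To pass to general initial data, say that vectors $\psi=\psi_{\eps,N}$ \emph{represent} $\Theta\in\mathcal H$ if $\|\psi-\iota_N\Theta'\|\to\|\Theta-\Theta'\|$ in the above iterated sense for all $\Theta'\in\cD$. We identify $L^2(\T)$ with $L^2([-L/2,L/2]^3)\subset L^2(\R^3)$ and write $\varrho[\psi]$ for the reduced density matrix of the tracer.

\begin{theorem}\label{thm:gen}
If $\psi$ represents $\Theta\in\mathcal H$, then $e^{-it\hat H}\psi$ represents $e^{-itH^\BF}\Theta$. Moreover, for every $T>0$,
\[
\lim_{\eps\to0}\limsup_{N\to\infty}\sup_{|t|\le T}\operatorname{Tr}\Big|\varrho\big[e^{-itH_N}\psi\big]-\varrho\big[e^{-itH^\BF}\Theta\big]\Big|=0 .
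\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main} with $F=1$, the map $\iota_N$ preserves scalar products in the limit. In particular $\varrho[\iota_N\Theta']\to\varrho[\Theta']$ for $\Theta'\in\cD$, as these operators act on a fixed finite-dimensional space. Approximating $\Theta$ by an element of $\cD$ and using unitarity gives the first claim, uniformly for $|t|\le T$. The orbit $\{e^{-itH^\BF}\Theta:|t|\le T\}$ is covered by finitely many balls of radius $\delta$ with centres $\Theta'\in\cD$. Comparing with these centres shows that the limit in the second claim is $O(\delta)$.
\end{proof}

\begin{remark}
The proof gives no rate and does not cover hard cores. It determines the spectrum seen by local states, but does not show that $\inf\operatorname{spec}\hat H$ converges.
\end{remark}

\section{Proof of convergence}

We will construct approximate solutions of $\partial_tG=-\hat HG$ by averaging explicit product functions over the paths of the tracer. Their error is small after one application of the resolvent, and their limits generate a core for $H^\BF$. This gives convergence of resolvents without any estimate on the true time evolution, and without a uniform lower bound on $\hat H$.

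The input on the energy is the theorem of Basti, Cenatiempo and Schlein~\cite{BCS}. For radial, compactly supported $0\le V\in L^3$, it bounds the thermodynamic energy density at small density $\rho_0$ by
\[
4\pi a_V\rho_0^2\big(1+\tfrac{128}{15\sqrt\pi}(\rho_0a_V^3)^{1/2}\big)+C\rho_0^{5/2+1/10}.
\]
This density does not depend on the boundary conditions. After scaling, there is thus $N_0(\eps)$ such that for $N\ge N_0(\eps)$ we have $L\ge1/\eps$ and
\begin{equation}\label{eq:LHY}
\frac{E_N}{L^3}\le\frac{\mu\rho}2+e_{\rm LHY}+C\eps^{2/5},\qquad e_{\rm LHY}=\frac12\int\Big(\omega-k^2-\mu+\frac{\mu^2}{2k^2}\Big)\dk .
\end{equation}
It suffices to prove Theorem~\ref{thm:main} along an arbitrary sequence with $\eps\to0$ and $N\ge N_0(\eps)$. We fix one, and unlabelled limits refer to it. Constants in $\lesssim$ depend only on $V,W,\kappa$ and fixed test functions. For random variables, $\|\cdot\|$ is the norm of $L^2(\PP)$; for functions of $y$, $\|\cdot\|_q$ is the Lebesgue norm. We use the three scales
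\[
\sigma_0=\eps^{8/5}\ll\sigma_1=\eps^{5/4}\ll\sigma_2=\eps^{7/8}.
\]

Let $p_\sigma$ and $P_\sigma$ be the kernels of $e^{\sigma\Delta}$ and $e^{-\sigma\omega}$. With the modified Bessel function $I_1$,
\[
\varpi(k)=\mu-\mu\int_0^\infty e^{-sk^2}e^{-\mu s}I_1(\mu s)\,\frac{ds}s,\qquad\varpi(0)=0 .
\]
Hence $\varpi$ is bounded on all $L^q$, and $-\omega$ generates a symmetric process $Z$: Brownian motion plus independent jumps at rate $\mu$. In particular $P_\sigma$ is the convolution of $p_\sigma$ with a probability measure, and on $\R^3$ and $\T$
\begin{equation}\label{eq:P}
\|\nabla^lP_\sigma\|_q\lesssim\sigma^{-l/2-\frac32(1-1/q)}\qquad(\sigma\le L^2).
\end{equation}
Since $\PP$ is translation invariant, convolving $g$ with a probability measure does not increase $\|\phi(g)\|$ or $\|R(g)\|$.

Our first estimate is a bound of Ruelle's type~\cite{Ru} for the $k$-point densities $\rho_k$ of $\PP$.

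\begin{lemma}\label{lem:ruelle}
For $k\le1/\eps$ we have $\rho_k\le(C\rho)^k$. Moreover, $\E|D_1|^4\le\eps^{-C}$.
\end{lemma}

\begin{proof}
Keep $\T$ fixed and vary the particle number. The bosonic ground state is also the absolute one. Adding a particle in the constant state gives $0\le E_l-E_{l-1}\le\|V\|_1$ for $l\le N$. Therefore, for any Lipschitz $F$ and any $j$,
\begin{equation}\label{eq:tag}
\E|\nabla F|^2=\langle F\Psi,(H_N^B-E_N)F\Psi\rangle\ge\Big\langle F\Psi,\Big(-\Delta_j+\sum_{l\ne j}V_\eps(y_j-y_l)-\|V\|_1\Big)F\Psi\Big\rangle .
\end{equation}
Divide $\T$ into cubes of volume $\eta/\rho$, with $\eta$ comparable to a small constant. If a cube contains $y_l$, then $V_\eps(\cdot-y_l)\ge c\rho^2$ on a subset of it of measure $c\rho^{-3}$. By the Sobolev inequality $\|\psi-\bar\psi\|_6\lesssim\|\nabla\psi\|_2$, the mean $\bar\psi$ of a function on this cube satisfies $|\bar\psi|^2\lesssim\rho\int(|\nabla\psi|^2+V_\eps(\cdot-y_l)|\psi|^2)$. With the Poincaré inequality,
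\[
\int|\psi|^2\lesssim\eta\int\big(|\nabla\psi|^2+V_\eps(\cdot-y_l)|\psi|^2\big).
\]
Let $\chi(y)=e^{-\operatorname{dist}(y,0)}$ and $\mathsf N=\sum_j\chi(y_j)$. Particles that are alone in their cube contribute at most $C\rho/\eta$ to $\mathsf N$. Taking $F=\chi(y_j)^{1/2}\mathsf N^{k/2}$ in~\eqref{eq:tag} and summing over $j$ gives
\[
\eta^{-1}\E\big[\mathsf N^k(\mathsf N-C\rho/\eta)\big]\le C\,\E\big[\mathsf N^k(\mathsf N+k^2)\big].
\]
For small $\eta$, induction yields $\E\mathsf N^k\le(C\rho)^k$ for $k\le1/\eps$.

The kernel of $e^{-H_N^B}$ is bounded by that of $(e^{\Delta})^{\otimes k}\otimes e^{-H^B_{N-k}}$. Apply this to $\Psi$ and take the $L^2$-norm in the last $N-k$ variables. We get $\rho_k^{1/2}\le C^kp_1^{\otimes k}*\rho_k^{1/2}$. By the inequalities of Jensen and Hölder, and $p_1\lesssim\chi$, this gives $\rho_k\le C^k\E\mathsf N^k$.

Finally, $-\Delta_1$ and $H^B_{N-1}-E_{N-1}$ commute and are non-negative. The eigenvalue equation thus gives $\|\Delta_1\Psi\|_2\le C+\|\sum_{l\neq1}V_\eps(y_1-y_l)\|\le\eps^{-C}$. An integration by parts in $y_1$ (cf.~\cite{LV}) gives
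\[
\int|\nabla_1\Psi|^4\Psi^{-2}=\int\Psi^{-1}\operatorname{div}_1\big(|\nabla_1\Psi|^2\nabla_1\Psi\big)\lesssim\Big(\int|\nabla_1\Psi|^4\Psi^{-2}\Big)^{1/2}\|\Delta_1\Psi\|_2 .\qedhere
\]
\end{proof}

Moments of sums of non-negative functions of the particles are therefore bounded by those for a Poisson process of intensity $C\rho$. In particular, for integers $p\le1/\eps$,
\begin{equation}\label{eq:mom}
\|n(F)\|\lesssim\|F\|_1+\eps\|F\|_2,\qquad\|n(F)\|_{L^p(\PP)}\lesssim\|F\|_1+p\eps^2\|F\|_\infty .
\end{equation}
Taking $p\approx\log^2\eps$ we see that, for each $F$,
\begin{equation}\label{eq:dens}
|n(F)|\lesssim\|F\|_1+\eps^2\log^2\!\eps\,\|F\|_\infty
\end{equation}
outside an event of probability $O(\eps^m)$ for every $m$. Whenever we use~\eqref{eq:dens} inside an expectation, the integrand has a moment of order greater than one that is bounded by a power of $1/\eps$, by Lemma~\ref{lem:ruelle}. The exceptional event then contributes $O(\eps^m)$, and we omit it.

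The remaining facts about the gas are proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:gas}
\begin{enumerate}
\item[(a)] $\|\phi(p_\sigma)\|\lesssim\sigma^{-3/4}$ for $0<\sigma\le1$.
\item[(b)] $\|R(p_\sigma)\|\lesssim\sigma^{-31/32}$ for $\sigma_0\le\sigma\le1$, and $\|R(p_\sigma)\|\to0$ for each fixed $\sigma>0$.
\item[(c)] For real Schwartz functions $g$, the $\phi(g)$ converge to the $\Phi(g)$ jointly in law and with their second moments.
\item[(d)] $\|\sum_jF(y_j)|D_j|\|\to0$, uniformly over $F\ge0$ with $\|F\|_1\lesssim\eps^{9/5}$, $\|F\|_2\lesssim\eps^{21/20}$ and $\|F\|_\infty\lesssim\eps^{-1}$.
\end{enumerate}
\end{proposition}

By (a), statement (c) extends to $g\in p_\sigma*L^1(\R^3)$.

\subsection{The path measure of the tracer}

Let $\WW$ be the law of a Brownian motion $X$ in $\R^3$ with generator $\kappa\Delta$ and $X_0=0$. Fix a continuous path $X$ and $J=[a,b]\subset[0,1]$. With $\mathsf E_y$ the expectation for $Z$ started at $y$, define on $\T$
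\[
\theta^+_J(y)=\frac1\eps\Big(1-\mathsf E_ye^{-\int_a^bW_\eps(Z_{u-a}-X_u)du}\Big),\qquad A_J(X)=-\frac1\eps\int_\T\theta_J^+ .
\]
Thus $e^{A_J}$ is the survival probability of $X$ among a Poisson system of moving traps, as in~\cite{DGRS}. The functional $A_J$ is even, depends only on the increments of $X$ in $J$, and satisfies $-\|W\|_1|J|/\eps\le A_J\le0$.

Since $\|P_\sigma*W_\eps\|_\infty\lesssim\min(\eps^{-2},\eps\sigma^{-3/2})$, Jensen's inequality gives $1-\eps\theta_J^+\ge c>0$. Duhamel's formula reads
\begin{equation}\label{eq:theta}
\theta_J^+=\int_a^bP_{u-a}*m_u\,du,\qquad m_u=\eps^{-1}W_\eps(\cdot-X_u)\big(1-\eps\theta^+_{[u,b]}\big).
\end{equation}
We regard $m_u$ as a function on $\R^3$, supported within distance $C\eps$ of $X_u$. It satisfies $0\le m_u\lesssim\eps^{-3}$ and $\int m_u\le\|W\|_1$. Reversing time defines $\theta_J^-=\int_a^bP_{b-s}*m_s^-ds$. The Markov property and the symmetry of $Z$ give
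\begin{equation}\label{eq:cross}
A_{[a,c]}-A_{[a,b]}-A_{[b,c]}=\langle\theta^-_{[a,b]},\theta^+_{[b,c]}\rangle=\int_a^b\!\!\int_b^c\langle m_s^-,P_{u-s}*m_u\rangle\,du\,ds .
\end{equation}
This cross term is $O(\min(b-a,c-b)^{1/2})$, uniformly in $X$.

The counterpart of $A_J$ for $H_\Lambda$ is Feynman's action~\cite{F2}
\[
A_J^\Lambda=\gamma^2\iint_{a<s<u<b}P^\Lambda_{u-s}(X_u-X_s)\,ds\,du,\qquad P^\Lambda_\sigma=P_\sigma*\delta_0^\Lambda .
\]
Here $|\nabla^lP_\sigma^\Lambda|\lesssim\sigma^{-(3+l)/2}$. Its cross terms obey the same bound, and as $\Lambda\to\infty$ they converge uniformly to the bounded continuous functional
\begin{equation}\label{eq:crosslim}
\gamma^2\int_a^b\!\!\int_b^cP_{u-s}(X_u-X_s)\,du\,ds .
\end{equation}

The scattering length of $W$ enters through a law of large numbers.

\begin{lemma}\label{lem:charge}
For every interval $J'\subset J$ and $\delta>0$ there is $c>0$ such that, for small $\eps$,
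\[
\WW\Big(\Big|\int_{J'}\!\int m_u(y)\,dy\,du-\gamma|J'|\Big|>\delta\Big)\le e^{-c/\eps^2}.
\]
The same holds for $m^-$.
\end{lemma}

\begin{proof}
We have $\int m_u=\int W(y)\,\mathsf E_{X_u+\eps y}\exp(-\int_u^bW_\eps(Z_{s-u}-X_s)ds)\,dy$. For $u\le b-T\eps^2$, stopping the time integral at $u+T\eps^2$ changes this by $O(T^{-1/2})$. The result is bounded and depends only on the increments of $X$ in $[u,u+T\eps^2]$. Jumps of $Z$ in this time have vanishing probability. By scaling, the $\WW$-mean thus tends to $\int W(y)\mathsf E\exp(-\int_0^TW(y+B_s)ds)dy$, where $B$ has generator $(1+\kappa)\Delta$. As $T\to\infty$ this converges to $\int Wf_W=\gamma$.

Fix $T$ large and cut $J'$ into intervals of length $T\eps^2$. The contributions of the even intervals are independent, and so are those of the odd ones. Hoeffding's inequality gives the claim.
\end{proof}

Let $\nu_t$ and $\nu_t^\Lambda$ be the probability measures on $C([0,t],\R^3)$ proportional to $e^{A_{[0,t]}}\WW$ and $e^{A^\Lambda_{[0,t]}}\WW$. For a small $t_0\in(0,1]$, fixed in the next proof, set
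\begin{equation}\label{eq:e}
\mathsf e=-\frac1{t_0}\log\int e^{A_{[0,t_0]}}d\WW,\qquad z(t)=e^{t\mathsf e}\int e^{A_{[0,t]}}d\WW ,
\end{equation}
and define $\mathsf e_\Lambda$, $z_\Lambda(t)$ in the same way. By Lemma~\ref{lem:charge}, $\eps\mathsf e\to\gamma$.

\begin{proposition}\label{prop:path}
For $0<t\le t_0$, the measures $\nu_t$ (as $\eps\to0$) and $\nu^\Lambda_t$ (as $\Lambda\to\infty$) converge weakly to the same limit $\nu_t^\infty$. The functions $\log z$ and $\log z_\Lambda$ are uniformly bounded on $[0,t_0]$ and converge pointwise to the same limit $\log z_\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: convexity.} We claim that
\begin{equation}\label{eq:hess}
\Big|\frac{d^2}{d\tau^2}A_J(X+\tau\eta)\Big|\lesssim|J|^{1/2}\int_J|\dot\eta|^2,
\end{equation}
and likewise for $A^\Lambda_J$. Write $W_u=W_\eps(Z_{u-a}-X_u)$. Then
\[
A_J=-\frac{\|W\|_1|J|}\eps+\iint_{a<s<u<b}\rho\int_\T\mathsf E_y\big[W_sW_ue^{-\int_s^uW_r\,dr}\big]dy\,ds\,du .
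\]
A shift of $X$ by $\tau\eta$ can be undone by shifting the Brownian part $B$ of $Z$. By the Cameron-Martin formula this inserts the factor $\exp(-\frac\tau2\int_s^u\dot\eta\,dB-\frac{\tau^2}4\int_s^u|\dot\eta|^2)$. Given the increment $\zeta$ of $B$ over $[s,u]$, the second derivative of this factor at $\tau=0$ has absolute mean $\lesssim(1+|\zeta|^2/(u-s))\int_s^u|\dot\eta|^2$.

Now drop $e^{-\int W}\le1$ and use $\rho\|W_\eps\|_1^2=\|W\|_1^2$ and $(1+|\zeta|^2/\sigma)p_\sigma(\zeta)\lesssim p_{2\sigma}(\zeta)$. The second derivative of the $(s,u)$-integrand is $\lesssim(u-s)^{-3/2}\int_s^u|\dot\eta|^2$. For $A^\Lambda_J$ this bound is immediate. Integrating over $s,u$ gives~\eqref{eq:hess}.

For small $t_0$ both measures are therefore uniformly log-concave. By the Brascamp-Lieb inequality~\cite{BL}, applied to polygonal approximations, they satisfy a Poincaré inequality for the Cameron-Martin gradient with a uniform constant. They are also even. Hence the fourth moment of $X_u-X_s$ is $\lesssim|u-s|^2$, and both families are tight.

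The density of $\nu_t$ is at most $e^{C/\eps}$. So Lemma~\ref{lem:charge} shows that
\begin{equation}\label{eq:mconv}
m_u(y)\,dy\,du-\gamma\delta_{X_u}(dy)\,du\to0\quad\text{weakly, in $\nu_t$-probability,}
\end{equation}
and likewise for $m^-$. Thus the difference of~\eqref{eq:cross} and~\eqref{eq:crosslim} tends to zero in $L^2(\nu_t)$; the region $u-s<\delta$ contributes only $O(\delta^{1/2})$. By the Cameron-Martin formula this remains true after any fixed shift $X\mapsto X+\tau\eta$.

\emph{Step 2: comparison of gradients.} Write $A=A_{[0,t]}$. For $J=[a,b]\subset[0,t]$, let $\eta_J(r)=|J\cap[0,r]|\,\mathbf u$ with a unit vector $\mathbf u$, and let $\partial_J$ be the derivative in this direction. We show that
\begin{equation}\label{eq:delta}
\delta(\eps,\Lambda):=\sup_{J,\mathbf u}|J|^{-2/3}\|\partial_J(A-A^\Lambda)\|_{L^2(\nu_t)}\quad\text{satisfies}\quad\lim_{\Lambda\to\infty}\limsup_{\eps\to0}\delta=0 .
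\end{equation}
We use two facts. If $J_i$ are non-overlapping intervals of length at most $\sigma$, then $\partial_J\sum_iA_{J_i}$ is odd. By~\eqref{eq:hess} and the Poincaré inequality,
\begin{equation}\label{eq:odd}
\Big\|\partial_J\sum_iA_{J_i}\Big\|_{L^2(\nu_t)}\lesssim\sigma^{1/2}|J|^{1/2}.
\end{equation}
For $I=A-\sum_iA_{J_i}$ and $\tau>0$, Taylor's formula and~\eqref{eq:hess} give
\begin{equation}\label{eq:taylor}
|\partial_JI(X)|\le\tau^{-1}|I(X+\tau\eta_J)-I(X)|+C\tau|J| .
\end{equation}
Both facts also hold for $A^\Lambda$, with the same measure $\nu_t$.

First take the partition $[0,a],J,[b,t]$. The outer two actions have vanishing derivative, and $\|\partial_JA_J\|_{L^2(\nu_t)}\lesssim|J|$. By~\eqref{eq:cross},
\[
I=\int_0^a\!\!\int_b^t\langle m_s^-,P_{u-s}*m_u\rangle\,du\,ds+O(|J|^{1/2}).
\]
The shift leaves $m_s^-$ unchanged and translates $m_u$ by $\tau|J|\mathbf u$. By~\eqref{eq:P} it changes the integral by $O(\tau|J|\log(2/|J|))$. With $\tau=|J|^{-1/4}$ we obtain
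\begin{equation}\label{eq:34}
\|\partial_JA\|_{L^2(\nu_t)}+\|\partial_JA^\Lambda\|_{L^2(\nu_t)}\lesssim|J|^{3/4}.
\end{equation}
Next fix $J$ and a partition of $[0,t]$ of mesh $\sigma$. Then $I$ is a finite sum of cross terms. By Step 1,~\eqref{eq:odd} and~\eqref{eq:taylor}, the iterated upper limit of $\|\partial_J(A-A^\Lambda)\|_{L^2(\nu_t)}$ is $\lesssim\sigma^{1/2}+\tau$, hence zero. As $\partial_J$ is additive in $J$,~\eqref{eq:34} provides the uniformity needed for~\eqref{eq:delta}.

\emph{Step 3: coupling.} Define $\mathsf b(X)\in L^2([0,t],\R^3)$ by $\partial_JA=\mathbf u\cdot\int_J\mathsf b$, and $\mathsf b^\Lambda$ similarly. The measure $\nu_t$ is invariant for the Langevin equation on path space
\[
dX(\tau)=\Big(-X(\tau)+2\kappa\int_0^{\cdot}\mathsf b(X(\tau))\Big)d\tau+\sqrt2\,d\mathsf B(\tau),
\]
where $\mathsf B$ is the Wiener process with $\mathsf B(1)\sim\WW$. This standard fact follows from the finite-dimensional case by polygonal approximation: for fixed $\eps$, the functional $A$ is bounded and continuous and satisfies~\eqref{eq:hess}.

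Run this equation and the one for $A^\Lambda$ with the same noise, starting in $\nu_t$ and $\nu_t^\Lambda$. Write the difference of the solutions as $X-X'=e^{-\tau}(X(0)-X'(0))+\zeta$, and let $[\zeta]=\sup_{s<u}(u-s)^{-2/3}\|\zeta_u-\zeta_s\|_{L^2}$. This is bounded in $\tau$, by~\eqref{eq:34} and the boundedness of $\mathsf b^\Lambda$. Since
\[
\mathsf b^\Lambda(X)(r)=\gamma^2\iint_{s<r<u}\nabla P^\Lambda_{u-s}(X_u-X_s)\,ds\,du,\qquad\iint_{s<r<u}(u-s)^{-5/2+2/3}\lesssim t^{1/6},
\]
we have $\|\mathsf b^\Lambda(X)(r)-\mathsf b^\Lambda(X')(r)\|_{L^2}\le Ct^{1/6}[\zeta]+C_\Lambda e^{-\tau}$. Therefore
\[
[\zeta(\tau)]\le C\int_0^\tau e^{\tau'-\tau}\big(\delta(\eps,\Lambda)+t^{1/2}[\zeta(\tau')]+C_\Lambda e^{-\tau'}\big)d\tau' .
\]
For small $t_0$ this gives $\limsup_{\tau\to\infty}[\zeta]\lesssim\delta(\eps,\Lambda)$. So each finite-dimensional marginal of $\nu_t$ is within Wasserstein distance $O(\delta(\eps,\Lambda))$ of that of $\nu_t^\Lambda$. By~\eqref{eq:delta}, every limit point of one family equals every limit point of the other.

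\emph{Step 4: normalization.} If $I=A_{[0,t]}-A_{[0,s]}-A_{[s,t]}$, then
\[
\log z(s)+\log z(t-s)-\log z(t)=\log\int e^{-I}d\nu_t ,
\]
and similarly for $z_\Lambda$. The right side is uniformly bounded. Hence $|\log z(s)|\le\frac12\sup|\log z|+C$ for $s\le t_0/2$. As $z(t_0)=1$, the same follows for $s\ge t_0/2$, and $\log z$ is uniformly bounded. By Steps 1 and 3 the right side has the same limit in both models. The difference of any pointwise limit points of $\log z$ and $\log z_\Lambda$ is therefore additive, bounded and zero at $t_0$, so it vanishes.
\end{proof}

\subsection{Approximate solutions}

Fix $f\in C_c^\infty(\R^3)$ and $g=p_{\delta_0}*g'$, with $\delta_0>0$ and $g'$ a real Schwartz function. The corresponding vectors $\Theta=f\otimes e^{i\Phi(g)}\Omega$ are total in $\mathcal H$. For a path $X$ and $0\le s\le t\le t_0$, put
\[
\theta_s=\theta^+_{[s,t]},\qquad\vartheta_s=-\eps^{-1}\log(1-\eps\theta_s),\qquad g_s=P_{t-s}*g,
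\]
\[
B_s=-\int_s^t\!\!\int\big(\theta_u\varpi\theta_u+2i\nabla\theta_u\cdot\nabla g_u+|\nabla g_u|^2\big)dy\,du .
\]
Note that $-\partial_s\theta_s+\omega\theta_s=m_s$.

Our ansatz is built on $\prod_j(1-\eps\theta_s(y_j))$. This product is too large on configurations with a density deficit, so we correct it on each scale. Let $h\ge0$ be smooth, with $h(\xi)=0$ for $\xi\ge-1$ and $h(\xi)=-\xi-2$ for $\xi\le-3$. For large $M$ set $\lambda_\sigma=M\sigma^{-4/5}$ and
\[
\xi_\sigma(y)=\lambda_\sigma^{-1}\phi(P_\sigma(\cdot-y)),\qquad\cN_s=\int_s^t\!\!\int m_u(y)\,\lambda_{u-s}\,h(\xi_{u-s}(y))\,dy\,du .
\]
As $\phi(P_\sigma)\ge-1/\eps$, only $u-s\ge\sigma_1$ contributes. We define
\begin{equation}\label{eq:G}
w_s=e^{i\phi(g_s)+B_s-\cN_s}\prod_j\big(1-\eps\theta_s(y_j)\big),\qquad G_t(x)=e^{t\mathsf e}\int f(x+X_t)\,w_0(x+X)\,d\WW .
\end{equation}
We can write $w_0=e^{A_{[0,t]}}\cW e^{-\cN_0}$ with
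\[
\cW=\exp\Big(-\phi(\theta_0)-n\big(\tfrac{\vartheta_0-\theta_0}\eps\big)+i\phi(g_0)+B_0\Big).
\]
Now $\vartheta_0\ge\theta_0$, $\xi+h(\xi)\ge-3$, and $\lambda_\sigma$ is integrable. By~\eqref{eq:theta} this gives, for all paths and configurations,
\begin{equation}\label{eq:wbound}
|\cW|e^{-\cN_0}\le e^{CM}.
\end{equation}

Define $r_s$ by $(\partial_s-\cL-\sum_jW_\eps(X_s-y_j))w_s=w_sr_s$. Let $\cR_t$ be given by the formula for $G_t$ with $w_0r_0$ in place of $w_0$. For fixed $X$, apply Itô's formula to $w_s$, multiplied by the Feynman-Kac weight, along the diffusion generated by $-\cL$. This is allowed because $\theta_s$ solves a heat equation with bounded source, and so lies in every parabolic Sobolev space $W^{1,2}_q$, $q<\infty$. Averaging over $X$ and using its Markov property, we obtain in the ground-state representation
\begin{equation}\label{eq:duhamel}
G_t=e^{-t\hat H}G_0-\int_0^te^{-(t-s)\hat H}\cR_s\,ds .
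\end{equation}

The cutoff is rarely active. To quantify this, set
\[
b_\sigma(y)=\big(\lambda_\sigma^{-1}|\phi(P_{\sigma/2}(\cdot-y))|-\tfrac12\big)_+ .
\]
By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\mathbf 1_{|\xi_\sigma|\ge1}+h(\xi_\sigma)\lesssim P_{\sigma/2}*b_\sigma .
\end{equation}

\begin{lemma}\label{lem:tail}
For large $M$ and small $\eps$ we have $\E b_\sigma\lesssim\sigma^{8/5}$ on $[\sigma_1,1]$, and
\[
\limsup\int_{\sigma_1}^1\lambda_\sigma^2\,\E b_\sigma\,\frac{d\sigma}\sigma\lesssim e^{-cM^2}.
\]
\end{lemma}

\begin{proof}
Let $Y$ be the stationary diffusion generated by $-\cL$, and $T\ge1$. Itô's formula for $\phi(P_{-\tau})(Y(\tau))$ on $[-T,-\sigma/2]$ shows that $|\phi(P_{\sigma/2})|$ is stochastically bounded by $|\mathsf M_\sigma|+\Xi$, where
\[
\Xi=|\phi(P_T)(Y(-T))|+\int_{\sigma_1/2}^T|R(P_s)(Y(-s))|\,ds
\]
and $\mathsf M_\sigma$ is a stochastic integral with quadratic variation $2\int_{\sigma/2}^Tn(|\nabla P_s|^2)(Y(-s))\,ds$. By~\eqref{eq:mom} and the Burkholder-Davis-Gundy inequality, $\|\mathsf M_\sigma\|_{L^p}\le C\sqrt p\,\sigma^{-3/4}$ for fixed $p$ and small $\eps$. Choose $p=cM^2\ge40$ with $c$ small. Then
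\[
\E b_\sigma\le\E\big(4|\mathsf M_\sigma|/\lambda_\sigma\big)^p+\lambda_\sigma^{-1}\E(\Xi-\lambda_\sigma/4)_+\le e^{-p}\sigma^2+\lambda_\sigma^{-1}\E(\Xi-\lambda_\sigma/4)_+ .
\]
The last term is at most $\lambda_\sigma^{-2}\E\Xi^2$. Its contribution to the integral is $\lesssim\int_0^\infty\E(\Xi-\lambda/4)_+d\lambda\lesssim\E\Xi^2$. By Proposition~\ref{prop:gas}(b),(c), $\limsup\E\Xi^2\le\|\Phi(P_T)\Omega\|^2\lesssim T^{-3/2}$. Let $T\to\infty$.
\end{proof}

\begin{lemma}\label{lem:res}
We have $\limsup\sup_{t\le t_0}\|(\hat H\pm i)^{-1}\cR_t\|\lesssim e^{CM-cM^2}$.
\end{lemma}

\begin{proof}
We drop the index of $\theta_0$ and $\vartheta_0$. The chain rule and~\eqref{eq:calc} give
\begin{align}
r_0={}&R(\theta)+Q(\vartheta-\theta)-iR(g_0)\label{eq:r1}\\
&-n\Big(\frac{\theta\varpi\theta}{1-\eps\theta}+2i\nabla\vartheta\cdot\nabla g_0+|\nabla g_0|^2\Big)+\int\big(\theta\varpi\theta+2i\nabla\theta\cdot\nabla g_0+|\nabla g_0|^2\big)\label{eq:r2}\\
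&-(\partial_s-\cL)\cN_s|_{s=0}+\nabla\cN_0\cdot\nabla\big(\cN_0+2\phi(\vartheta)-2i\phi(g_0)\big).\label{eq:r3}
\end{align}
All estimates below are uniform in $X$ and $t$. By~\eqref{eq:P} and~\eqref{eq:theta}, $\theta$ is bounded in $L^q$ for $q<3$, and $\nabla\theta$ in $L^q$ for $q<3/2$. Moreover $\theta\le\eps^{-1}$ and $|\nabla\theta|\lesssim\eps^{-2}$.

\emph{The terms~\eqref{eq:r1}.} Let $\theta^<$ be the part $u<\sigma_0$ of the integral~\eqref{eq:theta}. By Proposition~\ref{prop:gas}(a),(b) and dominated convergence, $R(\theta-\theta^<)$, $\phi(\varpi\theta^<)$ and $R(g_0)$ tend to zero in $L^2(\PP)$. What remains is $Q(\theta^<)+Q(\vartheta-\theta)$, which is bounded by
\begin{equation}\label{eq:sing}
\sum_jF_*(y_j)|D_j|,\qquad F_*=C\eps\big(|\nabla\theta^<|+\eps\theta|\nabla\theta|\big).
\end{equation}
Here $F_*\lesssim1/\eps$ and $\|F_*\|_1\lesssim\eps^{9/5}$. For the second summand this follows from Hölder's inequality with exponents close to $3$ and $3/2$, and $\eps\theta\le1$.

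\emph{The terms~\eqref{eq:r2}.} Let $F$ be one of $\theta\varpi\theta$, $\nabla\theta\cdot\nabla g_0$, $|\nabla g_0|^2$, $\theta^2$. It is bounded in $L^1\cap L^{5/4}$ and $|F|\lesssim\eps^{-2}$, so $\eps\|F\|_2\to0$. By~\eqref{eq:theta}, $\|F-p_\sigma*F\|_1\to0$ as $\sigma\to0$, uniformly in $\eps$. From~\eqref{eq:mom} and Proposition~\ref{prop:gas}(a),
\[
\Big\|n(F)-\int F\Big\|\lesssim\eps\sigma^{-3/4}+\|F-p_\sigma*F\|_1+\eps\|F\|_2 ,
\]
so the left side tends to zero. Also $\|n(\eps\theta|F|)\|\to0$, since $\|\eps\theta\|_5\to0$. Hence~\eqref{eq:r2} tends to zero in $L^2(\PP)$. For later use we note that also
\begin{equation}\label{eq:wick}
\big\|n\big(\tfrac{\vartheta-\theta}\eps\big)-\tfrac12\|\theta\|_2^2\big\|\to0 .
\end{equation}

\emph{The terms~\eqref{eq:r3}.} With $P_\sigma$ centred at $y$, we have
\[
(\partial_\sigma+\cL)\lambda_\sigma h(\xi_\sigma)=\lambda'_\sigma\,(h-\xi h')(\xi_\sigma)+h'(\xi_\sigma)R(P_\sigma)-\lambda_\sigma^{-1}h''(\xi_\sigma)\,n(|\nabla P_\sigma|^2).
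\]
The functions $h-\xi h'$, $h'$, $h''$ are bounded and vanish for $|\xi|\le1$. Let $F=\int_0^t|\nabla P_u|*m_u\,du$. Then~\eqref{eq:r3} is at most a constant times
\[
\int_{\sigma_1}^t\!\!\int m_\sigma(y)\Big[|R(P_\sigma)|+\mathbf 1_{|\xi_\sigma(y)|\ge1}\Big(\frac{\lambda_\sigma}\sigma+n\Big(|\nabla P_\sigma|\Big(\frac{|\nabla P_\sigma|}{\lambda_\sigma}+F+|\nabla g_0|\Big)\Big)\Big)\Big]dy\,d\sigma .
\]
The term with $R$ tends to zero as before. Split $F=F^<+F^>$ at $u=\sigma_1$. By~\eqref{eq:P}, $\||\nabla P_\sigma|F^>\|_1\lesssim\sigma^{-3/2}$ and $F^>\lesssim\sigma_1^{-1}$. So by~\eqref{eq:dens} the $n$-term without $F^<$ is $\lesssim\sigma^{-17/10}\le\lambda_\sigma/\sigma$. Put $q_\sigma=\int m_\sigma\mathbf 1_{|\xi_\sigma|\ge1}\le\|W\|_1$. Since $\int_\sigma^1\lambda_sds/s\lesssim\lambda_\sigma$,
\[
\E\Big(\int_{\sigma_1}^t\lambda_\sigma q_\sigma\frac{d\sigma}\sigma\Big)^2\lesssim\int_{\sigma_1}^t\lambda_\sigma^2\,\E q_\sigma\frac{d\sigma}\sigma\lesssim e^{-cM^2}+o(1)
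\]
by~\eqref{eq:jensen} and Lemma~\ref{lem:tail}. For the remaining part,~\eqref{eq:dens} gives $n(F^<)\lesssim\log^2\eps$ and $n(P_{\sigma/2}*F^<)\lesssim\sigma_1^{1/2}$. By~\eqref{eq:jensen} and translation invariance,
\[
\E\big[\mathbf 1_{|\xi_\sigma(y)|\ge1}n(F^<)^2\big]\lesssim\log^2\!\eps\;\E\big[b_\sigma(y)\,n(P_{\sigma/2}*F^<)\big]\lesssim\log^2\!\eps\;\sigma_1^{1/2}\sigma^{8/5}.
\]
As $|\nabla P_\sigma|\lesssim\sigma^{-2}$, this part has norm $\lesssim|\log\eps|\sigma_1^{1/4}\int_{\sigma_1}^1\sigma^{-6/5}d\sigma\to0$.

\emph{Conclusion.} We have bounded $|r_0|$ by~\eqref{eq:sing} plus a term of norm $\lesssim e^{-cM^2}+o(1)$. Since $\eps\mathsf e$ is bounded, so is $(\hat H\pm i)^{-1}(1+\eps(\hat H+\mathsf e))$. As $W\ge0$, the kernel of $(1+\eps(\hat H+\mathsf e))^{-1}$ is dominated by that of $(1+\eps\cL-\eps\kappa\Delta_x)^{-1}$. Hence
\[
\|(\hat H\pm i)^{-1}\cR_t\|\lesssim\big\|(1-\eps\kappa\Delta_x)^{-1}|\cR_t|\big\| .
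\]
Let $\mathsf Y(x)$ be the kernel of $(1-\eps\kappa\Delta)^{-1}$ multiplied by $e^{|x|}$. Then $\|\mathsf Y\|_1\lesssim1$ and $\|\mathsf Y\|_2\lesssim\eps^{-3/4}$. Bound $|f|$ by $Ce^{-\operatorname{dist}(\cdot,0)}$ and move this weight through the convolution. With~\eqref{eq:wbound} and Minkowski's inequality for the average over $\nu_t$, the right side is at most
\[
Cz(t)e^{CM}\Big(e^{-cM^2}+o(1)+\sup_X\Big\|\sum_j(\mathsf Y*F_*)(y_j)|D_j|\Big\|\Big).
\]
The last term tends to zero by Proposition~\ref{prop:gas}(d).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We compare the Hilbert spaces by bounded maps, as in~\cite{Tr}. There are uniformly bounded operators $\mathcal I:\mathcal F\to L^2(\PP)$ such that
\begin{equation}\label{eq:I}
\big\|\mathcal I\,F(\Phi(g_1),\dots,\Phi(g_l))-F(\phi(g_1),\dots,\phi(g_l))\big\|\to0
\end{equation}
for all bounded continuous $F$ and real Schwartz functions $g_i$. Indeed, choose an orthonormal basis of $\mathcal F$ consisting of such functions. Map the first $k$ of them to their microscopic versions and the others to zero. If $k\to\infty$ slowly enough, the Gram matrices tend to the identity and~\eqref{eq:I} holds, by Proposition~\ref{prop:gas}(c). We extend $\mathcal I$ to $\mathcal H$ by restricting $x$ to $[-L/2,L/2]^3$. Then $\|\mathcal I\Theta\|\to\|\Theta\|$ on $\mathcal H$, and $\|\mathcal I\Theta-\iota_N\Theta\|\to0$ on $\cD$.

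\begin{lemma}\label{lem:limit}
For a suitable choice of the additive constant in $H^\BF$, the vector $\Theta=f\otimes e^{i\Phi(g)}\Omega$ satisfies
\[
\lim_{M\to\infty}\limsup\big\|G_t-\mathcal Ie^{-tH^\BF}\Theta\big\|=0\qquad(0<t\le t_0).
\]
\end{lemma}

\begin{proof}
For $\Lambda\le\infty$ let $\theta^\Lambda_s=\gamma\int_s^tP^\Lambda_{u-s}(\cdot-X_u)du$. Define $B^\Lambda_0$ from it as above, on $\R^3$, and set
\[
\cW^\Lambda=\exp\big(-\Phi(\theta_0^\Lambda)-\tfrac12\|\theta_0^\Lambda\|_2^2+i\Phi(g_0)+B_0^\Lambda\big),
\]
\[
G^\Lambda_t(x)=z_\Lambda(t)\int f(x+X_t)\cW^\Lambda(x+X)\,d\nu^\Lambda_t .
\]
For finite $\Lambda$, the function $\exp(\Phi(ig_s-\theta_s^\Lambda)+\int_s^t\!\int(i\nabla g_u-\nabla\theta_u^\Lambda)^2)$ is annihilated by $\partial_s-d\Gamma(\omega)-\gamma\Phi(\delta^\Lambda_{X_s})$. At $s=0$ it equals $e^{A^\Lambda_{[0,t]}}\cW^\Lambda$, because $\int_0^t\langle\theta^\Lambda_s,\omega\theta_s^\Lambda\rangle ds=A^\Lambda_{[0,t]}-\frac12\|\theta_0^\Lambda\|_2^2$. The Feynman-Kac formula thus gives $G_t^\Lambda=e^{-t(H_\Lambda-\mathsf e_\Lambda)}\Theta$.

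We have $\theta_s^\Lambda\to\theta_s^\infty$ in $L^2$, uniformly in $s$ and $X$. Moreover, $X\mapsto\cW^\infty$ is bounded and continuous with values in $L^4$ of the Gaussian measure. By Proposition~\ref{prop:path}, $G^\Lambda_t\to G_t^\infty$. For $F\in C_c(\R)$ and $F_t(\lambda)=e^{-t\lambda}F(\lambda)$, we have
\[
F(H_\Lambda-E_\Lambda)G_t^\Lambda=e^{t(\mathsf e_\Lambda-E_\Lambda)}F_t(H_\Lambda-E_\Lambda)\Theta .
\]
Both operators converge, by~\eqref{eq:BF}. Take $g=0$ and $0\le f\ne0$, so that $G_t^\infty\neq0$, and $F=1$ on a large interval. It follows that $\mathsf e_\Lambda-E_\Lambda$ has a finite limit. We choose the constant in $H^\BF$ so that this limit is zero. Then the same identity gives $G_t^\infty=e^{-tH^\BF}\Theta$ for all $f,g$.

It remains to compare $G_t$ with $G_t^\infty$. By Proposition~\ref{prop:path},~\eqref{eq:mconv} and Skorokhod's theorem, we may realize the paths with laws $\nu_t$ so that almost surely they converge uniformly to a path $X\sim\nu^\infty_t$, and $m_u\,du\to\gamma\delta_{X_u}du$ weakly. Fix such a realization.

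The part $u<\delta$ of $\theta_0$ contributes $O(\delta^{1/4})$ to $\|\phi(\theta_0)\|$ and to $\|\theta_0\|_2$. The rest is $p_{\delta/2}$ convolved with a function that converges in $L^1(\R^3)$. The same splitting shows $\|\theta_0\|_2\to\|\theta_0^\infty\|_2$ and $B_0\to B_0^\infty$. Let $[\,\cdot\,]_M$ denote truncation of the modulus at the level $e^{CM}$ of~\eqref{eq:wbound}. By Proposition~\ref{prop:gas}(a),~\eqref{eq:wick} and~\eqref{eq:I},
\[
\big\|[\cW]_M-\mathcal I[\cW^\infty]_M\big\|\to0 .
\]
By~\eqref{eq:wbound}, $|\cW e^{-\cN_0}-[\cW]_M|^2\le e^{2CM}\cN_0$. By~\eqref{eq:jensen} and Lemma~\ref{lem:tail}, $\limsup\E\cN_0\lesssim e^{-cM^2}$. Finally, $[\cW^\infty]_M\to\cW^\infty$ in $\mathcal F$ as $M\to\infty$, uniformly in $X$. Dominated convergence in $x$ and in the path completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\chi\in C_c^\infty(0,t_0)$ write $G_\chi=\int\chi(t)G_t\,dt$, and similarly for $\cR$ and $G^\infty$. By~\eqref{eq:duhamel}, $G_\chi$ is in the domain of $\hat H$ and $\hat HG_\chi=G_{\chi'}-\cR_\chi$. Thus
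\[
(\hat H\pm i)^{-1}(G_{\chi'}\pm iG_\chi)=G_\chi+(\hat H\pm i)^{-1}\cR_\chi .
\]
Let $\eps\to0$ and then $M\to\infty$. By Lemmas~\ref{lem:res} and~\ref{lem:limit},
\begin{equation}\label{eq:final}
\big\|F(\hat H)\mathcal I\Theta'-\mathcal IF(H^\BF)\Theta'\big\|\to0
\end{equation}
holds for $F(\lambda)=(\lambda\pm i)^{-1}$ and $\Theta'=G^\infty_{\chi'}\pm iG^\infty_\chi=(H^\BF\pm i)G_\chi^\infty$.

These vectors are total. Indeed, a vector orthogonal to all of them is orthogonal to the range of the bounded operator $(H^\BF\pm i)e^{-tH^\BF}$ for $0<t<t_0$, and this range is dense. So~\eqref{eq:final} holds for all $\Theta'\in\mathcal H$. By the Stone-Weierstrass theorem it extends to all $F\in C_0(\R)$. As $\|\mathcal I\Theta'\|\to\|\Theta'\|$, the spectral measures of $\mathcal I\Theta'$ are then tight. This extends~\eqref{eq:final} to bounded continuous $F$, and makes it locally uniform in $t$ for $F(\lambda)=e^{-it\lambda}$. The theorem follows.
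\end{proof}

\appendix
\section{Density fluctuations in the ground state}\label{app}

Here we prove Proposition~\ref{prop:gas}. We compare $D_j$ with the logarithmic gradient of a Jastrow function and complete the square in the energy.

Write $\Ev=L^{-3}\E$. We use the stationary fields
\[
\phi_\sigma(x)=\phi(p_\sigma(x-\cdot)),\qquad n_\sigma=1+\eps\phi_\sigma,\qquad J_\sigma(x)=\eps\sum_jp_\sigma(x-y_j)D_j ,
\]
whose norms are taken at any one point. By~\eqref{eq:calc},
\begin{equation}\label{eq:cont}
\cL\phi_\sigma=-\Delta\phi_\sigma+2\operatorname{div}J_\sigma,\qquad\E[\phi_\sigma\cL\phi_\sigma]=\|\nabla p_\sigma\|_2^2 .
\end{equation}
It follows that $\|\nabla\phi_\sigma\|\lesssim\sigma^{-5/4}+\|J_\sigma\|$. Integrating $\partial_s\phi_s=\Delta\phi_s$ gives
\begin{equation}\label{eq:phiJ}
\|\phi_\sigma\|\lesssim\|\phi_\beta\|+\sigma^{-3/4}+\int_\sigma^\beta s^{-1/2}\|J_{s/2}\|\,ds\qquad(\sigma\le\beta\le1).
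\end{equation}
For $s\gtrsim\sigma_1$ we have $n_s\lesssim1$ in the sense of~\eqref{eq:dens}. So, by Jensen's inequality, the stationary fields $F$ below satisfy
\begin{equation}\label{eq:sample}
\Ev\,\eps^2\sum_j|p_s*F(y_j)|^2\le\E[n_s|F|^2]\lesssim\|F\|^2 .
\end{equation}

Fix a small $\beta>0$. Constants will not depend on $\beta$, provided that $\eps$ is small depending on $\beta$. Let
\[
\psi=\frac{\mu\eps^2}2\int_\beta^\infty p_s\,ds,\qquad\mathfrak f=f_V(\cdot/\eps^2)+\psi-\psi(0),\qquad u=\log\frac{\mathfrak f}{1-\psi(0)} .
\]
As $V$ is bounded, $\mathfrak f\ge c>0$. For $\sigma_1\le\sigma\le\beta$ put
\[
u_\sigma=u+\frac{\mu\eps^2}2\int_\sigma^\beta p_s\,ds,\qquad F_\sigma=-\frac\mu2\int_\sigma^\beta\nabla\phi_s\,ds .
\]
Outside the support of $V_\eps$ we have $1-f_V(\cdot/\eps^2)=\frac{\mu\eps^2}2\int_0^\infty p_sds$. Expanding the logarithm therefore gives, with $r=|x|+\eps^2$,
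\[
|u_\sigma|+r|\nabla u_\sigma|\lesssim\eps^2r^{-1}e^{-r/\sqrt\sigma}+\eps^4r^{-2}e^{-r}.
\]
In particular,
\begin{equation}\label{eq:u}
\begin{gathered}
\|u_\sigma\|_1+\|r\nabla u_\sigma\|_1\lesssim\eps^2\sigma,\qquad\|u_\sigma\|_2+\|r\nabla u_\sigma\|_2\lesssim\eps^2\sigma^{1/4},\\
\|\nabla u_\sigma\|_1\lesssim\eps^2\sigma^{1/2},\qquad\|\nabla u_\sigma\|_{4/3}\lesssim\eps^2\sigma^{1/8},\qquad\|\nabla u_\sigma\|_2\lesssim\eps .
\end{gathered}
\end{equation}
Define $d_j=D_j-\sum_{k\ne j}\nabla u(y_j-y_k)$. For each $\sigma$ we then have
\begin{equation}\label{eq:split}
D_j=d_j+\eps F_\sigma(y_j)+\sum_{k\ne j}\nabla u_\sigma(y_j-y_k).
\end{equation}
We will control the finite quantities
\[
K=\Ev\sum_j|d_j|^2,\qquad\cE=K+\frac\mu2\|\phi_{\beta/2}\|^2,\qquad\alpha=1+\sup_{\sigma_1/4\le\sigma\le\beta}\sigma^{3/4}\|\phi_\sigma\| .
\]
By~\eqref{eq:sample},
\begin{equation}\label{eq:F}
\Ev\sum_j|\eps F_\sigma(y_j)|^2\lesssim\alpha^2\sigma^{-1/2}.
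\end{equation}
Finally, with the sum running over distinct indices, set
\[
\cT(\xi,\xi')=\Ev\sum_{j,k,l}\xi(y_j-y_k)\cdot\xi'(y_j-y_l),\qquad\cT=\cT(\nabla u,\nabla u).
\]

\begin{lemma}\label{lem:energy}
We have $\cE\lesssim\beta^{-3/2}+|\cT|$. If $\|\phi_\sigma\|$ stays bounded for each fixed $\sigma$, then, with $q_\beta=2e^{-\beta k^2}-e^{-2\beta k^2}$,
\[
\cE\le e_{\rm LHY}+\frac12\int\Big(\mu e^{-\beta k^2}-\frac{\mu^2q_\beta}{2k^2}\Big)\dk+\cT+o(1).
\]
\end{lemma}

\begin{proof}
Expand $|d_j|^2$ and integrate the mixed term by parts. Up to periodization errors, which are exponentially small in $L\ge1/\eps$, this gives
\[
\frac{E_N}{L^3}=K+\frac12\int U\rho_2-\cT,\qquad U=V_\eps-\frac{2\Delta\mathfrak f}{\mathfrak f}=\frac{\mu\eps^2p_\beta+V_\eps(\psi-\psi(0))}{\mathfrak f},
\]
where $\rho_2$ is written as a function of the relative position. The part $\mu\eps^2p_\beta$ of $U$ contributes exactly $\frac\mu2(\rho+\|\phi_{\beta/2}\|^2-p_\beta(0))$. On the support of $V_\eps$ we have $|\psi-\psi(0)|\lesssim\eps^6\beta^{-3/2}$. Hence, in $L^1$,
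\[
\rho^2(U-\mu\eps^2p_\beta)\to\frac{\mu^2}2\,p_\beta\Big(\int_\beta^\infty p_s(0)\,ds+\int_0^\beta p_s\,ds\Big).
\]
The limit has integral $\frac{\mu^2}2\int q_\beta k^{-2}\dk\lesssim\beta^{-1/2}$. Now $\rho_2/\rho^2$ is bounded. Under the additional hypothesis it converges weakly to one, since $n_\sigma\to1$ in $L^2(\PP)$. Both claims follow from~\eqref{eq:LHY}.
\end{proof}

Let $j_\sigma$ be defined like $J_\sigma$, with $d_j$ in place of $D_j$.

\begin{lemma}\label{lem:current}
For $\sigma_0/2\le\sigma\le\beta$ and $\bar\sigma=\max(\sigma,\sigma_1)$,
\begin{equation}\label{eq:J}
\|J_\sigma\|\lesssim\big(1+\eps|\log\eps|\sigma^{-3/4}\big)\big(K^{1/2}+\alpha\bar\sigma^{-1/4}\big)+\sigma^{-1/2}\big(\eps^{1/4}+\eps^{5/4}\sigma^{-3/4}\big).
\end{equation}
In particular, $\|J_\sigma\|\lesssim K^{1/2}+\alpha\sigma^{-3/10}$ for $\sigma\ge\sigma_1/8$. Moreover,
\begin{equation}\label{eq:J1}
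\|J_1-j_1\|\lesssim\alpha\beta^{1/4}+\eps^{1/4},\qquad\E\Big|J_1-j_1+\frac\mu2\int_0^\beta\nabla\phi_{1+s}\,ds\Big|\lesssim\alpha^2\eps^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Insert~\eqref{eq:split} at the scale $\sigma_1$ into $J_\sigma(0)$. The part $d_j+\eps F_{\bar\sigma}(y_j)$ gives the first term of~\eqref{eq:J}, by the Cauchy-Schwarz inequality,~\eqref{eq:dens} and~\eqref{eq:F}.

The part $F_{\sigma_1}-F_{\bar\sigma}$ is $-\mu/2$ times the integral over $s\in[\sigma_1,\bar\sigma]$ of
\[
\eps^2\sum_jp_\sigma(y_j)\nabla\phi_s(y_j)=\nabla\phi_{\sigma+s}(0)+\frac\eps2\iint\big(p_\sigma(y)-p_\sigma(y')\big)\nabla p_s(y-y')\,\phi(dy)\phi(dy').
\]
The last kernel is the average over $\tau\in[0,1]$ of $(\nabla p_\sigma(\zeta_1)\cdot\zeta_2)\nabla p_s(\zeta_2)$, where $\zeta_1=\tau y+(1-\tau)y'$ and $\zeta_2=y-y'$. This is obtained from $p_\sigma(\zeta_1)p_s(\zeta_2)$ by derivatives of the form $\partial_{\zeta_1}$ and $s\,\partial_{\zeta_1}\partial^2_{\zeta_2}$. In these coordinates the covariance of $p_{s/4}(y)p_{s/4}(y')$ is at most $3s/2$, while that of $p_\sigma\otimes p_s$ is $\operatorname{diag}(2\sigma,2s)$. The kernel is therefore the convolution of $p_{s/4}\otimes p_{s/4}$ with a function of $L^1$-norm $\lesssim\sigma^{-1/2}$.

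Since $|\eps\phi_{s/4}|\lesssim1$, the quadratic term has norm $\lesssim\sigma^{-1/2}\alpha s^{-3/4}$. Its $L^1(\PP)$-norm is $\lesssim\eps\sigma^{-1/2}\alpha^2s^{-3/2}$. After integration in $s$, the linear and quadratic terms together have norm $\lesssim\alpha\sigma^{-1/4}$.

As $\nabla u_{\sigma_1}$ is odd, the last part is $\frac\eps2\sum_{j\ne k}(p_\sigma(y_j)-p_\sigma(y_k))\nabla u_{\sigma_1}(y_j-y_k)$. By Lemma~\ref{lem:ruelle} its norm is at most
\[
C\eps\big(\rho^2\|\nabla p_\sigma\|_1\|r\nabla u_{\sigma_1}\|_1+\rho^{3/2}\|\nabla p_\sigma\|_2\|r\nabla u_{\sigma_1}\|_1+\rho\|\nabla p_\sigma\|_2\|r\nabla u_{\sigma_1}\|_2\big).
\]
With~\eqref{eq:u} this gives the second term of~\eqref{eq:J}. The same computation with $\sigma=1$ and $s\in[\sigma_1,\beta]$ gives~\eqref{eq:J1}.
\end{proof}

\begin{lemma}\label{lem:three}
We have
\[
|\cT|\lesssim\alpha\int_{\sigma_1}^\beta s^{-1/4}\|J_{s/2}\|\,ds+\eps^{1/32}\big(K^{1/2}+\alpha\big).
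\]
\end{lemma}

\begin{proof}
Let $\xi_s=\nabla(u-u_s)$, so that $|\xi_s|\lesssim\eps^2/s$ and $\xi_s(0)=0$. Then
\[
\cT=-\mu\eps^2\int_{\sigma_1}^\beta\cT(\nabla p_s,\xi_s)\,ds+\cT(\nabla u_{\sigma_1},2\nabla u-\nabla u_{\sigma_1}).
\]
In both terms we integrate by parts in $y_k$. For the first one,
\[
\eps^2\cT(\nabla p_s,\xi_s)=2\eps^2\,\Ev\sum_{j,k,l}p_s(y_j-y_k)D_k\cdot\xi_s(y_j-y_l).
\]
With unrestricted indices this would be $2\,\Ev\,\eps^2\sum_jJ_s(y_j)\cdot F_s(y_j)$, which is $O(\|J_{s/2}\|\alpha s^{-1/4})$ by~\eqref{eq:sample} and~\eqref{eq:F}. It remains to estimate the added terms. Those with $k=j$ are $O(\eps\alpha s^{-7/4})$, because $\Ev\sum|D_j|^2\lesssim\rho$. By~\eqref{eq:dens} and~\eqref{eq:split}, those with $k=l$ are at most
\[
Cs^{-1}\eps^2\,\Ev\sum_k|D_k|\lesssim s^{-1}\big(\eps K^{1/2}+\eps\alpha\sigma_1^{-1/4}+\sigma_1^{1/2}\big).
\]
After integration in $s$, both are $O(\eps^{1/16}(K^{1/2}+\alpha))$.

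For the second term let $v=\frac12(1-e^{-2u_{\sigma_1}})$. Then $|v|\lesssim|u_{\sigma_1}|$ and $\nabla u_{\sigma_1}=\nabla v+2v\nabla u_{\sigma_1}$. The term thus equals
\[
2\,\Ev\sum_{j\ne k}v(y_j-y_k)\,D_{kj}\cdot D'_{jk},
\]
where $D_{kj}=D_k-\nabla u_{\sigma_1}(y_k-y_j)$ and $D'_{jk}=\sum_{l\ne j,k}(2\nabla u-\nabla u_{\sigma_1})(y_j-y_l)$. Set
\[
\tilde d_k=|d_k|+\eps|F_{\sigma_2}(y_k)|,\qquad S^\sigma_{jk}=\sigma^{1/2}+\sum_{l\ne j,k}\big(|\nabla u_\sigma|+|\nabla u_{\sigma_1}|\big)(y_j-y_l).
\]
By~\eqref{eq:split} and $\eps^2/\sigma_1\le\sigma_2^{1/2}$, we have $|D_{kj}|\lesssim\tilde d_k+S^{\sigma_2}_{kj}$ and $|D'_{jk}|\lesssim\min(S^\beta_{jk},\tilde d_j+S^{\sigma_2}_{jk})$. Hence
\[
|D_{kj}||D'_{jk}|\lesssim\tilde d_kS^\beta_{jk}+\tilde d_jS^{\sigma_2}_{kj}+S^{\sigma_2}_{kj}S^{\sigma_2}_{jk}.
\]
We now sort sums according to coinciding indices and use Lemma~\ref{lem:ruelle}, Young's inequality and~\eqref{eq:u}. For $\sigma\in\{\sigma_2,\beta\}$ this gives
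\begin{align*}
\Ev\sum_k\Big(\sum_{j\ne k}|v(y_j-y_k)|S^\sigma_{jk}\Big)^2&\lesssim\rho^3\|v\|_1^2+\rho^2\|v\|_2^2\lesssim\eps^{1/2},\\
\Ev\sum_{j\ne k}|v(y_j-y_k)|S^{\sigma_2}_{kj}S^{\sigma_2}_{jk}&\lesssim\rho^2\|v\|_1\sigma_2+\rho^3\|v\|_2\big(\eps^2\sigma_2^{1/8}\big)^2\lesssim\eps^{1/8}.
\end{align*}
By the Cauchy-Schwarz inequality and~\eqref{eq:F}, the second term is $\lesssim\eps^{1/4}(K^{1/2}+\alpha\sigma_2^{-1/4})+\eps^{1/8}$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gas}]
\emph{Step 1: uniform bounds.} By~\eqref{eq:phiJ} and Lemma~\ref{lem:current},
\[
\alpha\lesssim1+\beta^{3/4}\cE^{1/2}+\beta^{19/20}\alpha .
\]
For small $\beta$ the last term can be dropped. Lemmas~\ref{lem:current} and~\ref{lem:three} then give
\[
|\cT|\lesssim\alpha\beta^{3/4}K^{1/2}+\alpha^2\beta^{9/20}+\eps^{1/32}(K^{1/2}+\alpha)\lesssim1+(\beta^{3/2}+\eps^{1/32})\cE .
\]
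By Lemma~\ref{lem:energy} there is $\beta_0>0$ such that $\cE\lesssim\beta^{-3/2}$ and $\alpha\lesssim1$ for all $\beta\le\beta_0$.

The fields $J_\sigma$ and $\phi_\sigma$ do not depend on $\beta$, and their norms decrease in $\sigma$. Taking $\beta=\beta_0$ in~\eqref{eq:J}, we get
\begin{equation}\label{eq:Jfinal}
\|J_\sigma\|\lesssim\sigma^{-3/10}\ \text{ on }[\sigma_1/8,1],\qquad\|J_\sigma\|\lesssim\sigma^{-15/32}\ \text{ on }[\sigma_0/2,1].
\end{equation}
With~\eqref{eq:phiJ} this proves (a) for $\sigma\ge\eps^{4/3}$. For smaller $\sigma$, (a) follows from~\eqref{eq:mom}. The bound in (b) follows since $\|Q(p_\sigma)\|=2\|\operatorname{div}J_\sigma\|\lesssim\sigma^{-1/2}\|J_{\sigma/2}\|$.

For (d), use~\eqref{eq:split} with $\beta=\beta_0$ and $\sigma=\sigma_1$. By the Cauchy-Schwarz inequality,~\eqref{eq:dens} and~\eqref{eq:F}, the first two terms contribute a squared norm
\[
\lesssim\big(\rho\|F\|_1+\log^2\!\eps\,\|F\|_\infty\big)\|F\|_1\sigma_1^{-1/2}\to0 .
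\]
By Lemma~\ref{lem:ruelle} and~\eqref{eq:u}, the third contributes a norm $\lesssim\rho\sigma_1^{1/2}\|F\|_1+\eps^{-1}\|F\|_2\to0$.

Inserting~\eqref{eq:Jfinal} into Lemma~\ref{lem:three} also shows that
\begin{equation}\label{eq:Tsmall}
\limsup|\cT|\lesssim\beta^{9/20}\qquad(\beta\le\beta_0).
\end{equation}

\emph{Step 2: the limit.} We have to exclude that rare events carry a part of the second moments. To keep track of them, fix any free ultrafilter on our sequence and take all limits along it. Bounded sequences in $L^2(\PP)$, with the scalar product $\lim\E[\bar FF']$ and modulo null vectors, form a Hilbert space. Let $\Pi$ project onto the closure of the uniformly bounded sequences. Then $\Pi F=\lim_{M\to\infty}F\mathbf 1_{|F|\le M}$, and $\Pi F=0$ if $F\to0$ in probability.

Translations commute with $\Pi$ and act continuously on the smoothed fields. Let $\mathsf P(dk)$ be their spectral measure on the subspace where they act continuously. Fields with different $\sigma$ are related by the injective multipliers $e^{-\sigma k^2}$. Define
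\[
\mathsf s(dk)=e^{2k^2}\|\mathsf P(dk)\Pi\phi_1\|^2,\qquad\mathsf j(dk)=e^{2k^2}\|\mathsf P(dk)\Pi j_1\|^2 .
\]
By the Cauchy-Schwarz inequality, $K\ge\E[|j_\sigma|^2/n_\sigma]$. Here $n_\sigma\to1$ in probability and $n_\sigma\lesssim1$. So $\lim K\ge\|\Pi j_\sigma\|^2+c\|(1-\Pi)j_\sigma\|^2$. Letting $\sigma\to0$, we obtain
\begin{equation}\label{eq:lower}
\lim\cE\ge\mathsf j(\R^3)+\frac\mu2\int e^{-\beta k^2}\mathsf s(dk)+c\|(1-\Pi)j_1\|^2+c\|(1-\Pi)\phi_1\|^2 .
\end{equation}

Test $\cL\phi_1(0)$ against Lipschitz truncations of $\phi_1(x)$, and use~\eqref{eq:calc} and $n(F)\to\int F$. Removing the truncation gives
\begin{equation}\label{eq:sum}
\langle\Pi\phi_1,\mathsf P(dk)\Pi\cL\phi_1\rangle=k^2e^{-2k^2}\dk .
\end{equation}
Put $\tilde\omega_\beta=k^2+\mu-\mu e^{-\beta k^2}$ and
\[
\omega_\beta=\big(\tilde\omega_\beta^2+2\mu k^2e^{-\beta k^2}\big)^{1/2}=\big((k^2+\mu)^2-\mu^2q_\beta\big)^{1/2}.
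\]
By~\eqref{eq:cont} and~\eqref{eq:J1}, $\Pi(\cL-\tilde\omega_\beta)\phi_1=2\operatorname{div}\Pi j_1$. Expanding the square and using~\eqref{eq:sum}, we find on $k\ne0$
\[
\mathsf q(dk):=\frac{e^{2k^2}}{4k^2}\|\mathsf P(dk)\Pi(\cL-\omega_\beta)\phi_1\|^2\le\mathsf j(dk)+\frac\mu2e^{-\beta k^2}\mathsf s(dk)-\frac{\omega_\beta-\tilde\omega_\beta}2\dk .
\]
Combine this with~\eqref{eq:lower}, Lemma~\ref{lem:energy} and~\eqref{eq:Tsmall}:
\begin{multline*}
\mathsf q(\R^3\setminus\{0\})+\frac\mu2\mathsf s(\{0\})+c\|(1-\Pi)j_1\|^2+c\|(1-\Pi)\phi_1\|^2\\
\le e_{\rm LHY}-\frac12\int\Big(\omega_\beta-k^2-\mu+\frac{\mu^2q_\beta}{2k^2}\Big)\dk+C\beta^{9/20}.
\end{multline*}
The integrand is $O(\min(k^{-2},k^{-4}))$, uniformly in $\beta$. So the right side tends to zero as $\beta\to0$. Meanwhile $\omega_\beta\to\omega$, and $j_1\to J_1$ by~\eqref{eq:J1}.

We conclude that $\Pi\phi_1=\phi_1$, $\Pi J_1=J_1$, $\mathsf s(\{0\})=0$ and $\cL\phi_1=\omega\phi_1$. Here we used that $\cL\phi_1$ is a divergence and so has no component at $k=0$. The same identity then holds for every $\sigma>0$. Moreover,~\eqref{eq:sum} gives $\mathsf s(dk)=S(k)\dk$. As the ultrafilter was arbitrary, this proves (b). It also gives the convergence of second moments in (c), since $\|\phi(g-p_\sigma*g)\|\lesssim\sigma^{1/4}\|\Delta g\|_1$ by (a).

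\emph{Step 3: Gaussianity.} Let $g=\omega g'$, where $g'$ is real and $\hat g'\in C_c^\infty(\R^3\setminus\{0\})$. By (b) and~\eqref{eq:calc}, locally uniformly in $\tau$,
\[
\E\big[\phi(g)e^{i\tau\phi(g)}\big]=\E\big[(\cL\phi(g'))e^{i\tau\phi(g)}\big]+o(1)=i\tau\langle g,Sg\rangle\,\E e^{i\tau\phi(g)}+o(1).
\]
Hence $\E e^{i\tau\phi(g)}\to e^{-\tau^2\langle g,Sg\rangle/2}$. Such $g$ are dense in $L^2$, and the second moments converge, so this extends to all real Schwartz functions. By linearity of $\phi$, this proves (c).
\end{proof}

\end{document}
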